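\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\CA{{\mathcal A}}
\def\CO{{\mathcal O}}
\def\re{\mathop{\rm Re}\nolimits}
\def\im{\mathop{\rm Im}\nolimits}
\def\res{\mathop{\rm Res}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}
\def\<{\langle}
\def\>{\rangle}

\title[Price's law in even dimensions]{Price's law for the wave equation on stationary vacuum space-times of even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the late time tail of scalar waves on stationary, asymptotically flat space-times of even dimension $D\geq 6$ which are vacuum near infinity. No spatial symmetry is assumed. Under a weak local energy estimate, waves behave on compact sets like $t^{-(3D-8)}$, with an explicit coefficient proportional to the square of the mass. The result is unconditional for slowly rotating Myers--Perry black holes. We also compute the first singular term of the resolvent at zero frequency.
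\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the late time behaviour of waves on stationary space-times of dimension $D=d+1$, with $d\geq5$ odd, which solve the Einstein vacuum equations near infinity. We prove that the tail has size $t^{-(3d-5)}$, and that its coefficient involves only the mass and one flux integral. Angular momenta and higher multipole moments do not change the rate, although power counting suggests that they should. The underlying fact is that the first singularity of the cut-off resolvent at $z=0$ is $z^{3d-6}\log z$.

For $d=3$, the rate $t^{-3}$ was predicted by Price \cite{Pr}. The upper bound was proved in \cite{DSS} and \cite{Ta}, and the leading term on Kerr space-times was obtained by Hintz \cite{Hi} and by Angelopoulos, Aretakis and Gajic \cite{AAG}. When $d$ is even, a tail $t^{1-d}$ is already present in Minkowski space; for Myers--Perry black holes with $d=4$, see the recent work of Peters \cite{Pe}.

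When $d\geq5$ is odd, there is no tail in Minkowski space, and the tail created by the mass is unexpectedly small. Cardoso, Yoshida, Dias and Lemos \cite{CYDL} proposed the rate $t^{-(3d-5)}$ for the Schwarzschild--Tangherlini metric. Bizo\'n, Chmaj and Rostworowski \cite{BCR} explained heuristically that this is an effect of second order in the mass, the first order term being zero. Cancellations of this kind for radial potentials go back to \cite{CLSY}. The closest rigorous work is that of Luk and Oh \cite{LO}. As they explain in \cite[Section 1.1.3]{LO}, their method gives the bound $t^{-(2d-3)}$ for general stationary perturbations of size $|x|^{2-d}$. For the Schwarzschild--Tangherlini and Reissner--Nordstr\"om metrics it gives the exact rate $t^{-(3d-5)}$ of the spherical mode, after an additional analysis of these particular metrics. Without spherical symmetry, the metric also contains terms of sizes $|x|^{1-d},|x|^{-d},\ldots$, and these could produce the rates lying between $t^{-(2d-3)}$ and $t^{-(3d-5)}$. To our knowledge, it was not known whether they do, even for the rotating black holes of Myers and Perry \cite{MP}.

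Our approach comes from the paper of Bony and H\"afner \cite{BH} on local energy decay for short range perturbations of the Laplacian in odd dimensions. There, the strong Huygens principle makes the free resolvent regular at zero. The perturbed resolvent is then placed between free ones, through $R=R_0+R_0VR_0+R_0VRVR_0$, so that it only has to be bounded. The new observation here is that, for $d\geq5$, the first Born term of a perturbation with \emph{harmonic} coefficients is regular too. In wave coordinates, the vacuum equations say precisely that the metric is harmonic up to quadratic terms. We also borrow several known devices: commutation with the scaling field as in \cite{Ta}, iteration of the zero energy problem as in \cite{Hi}, a resolvent identity of Vodev \cite{Vo}, and the symmetric use of two approximate solutions, as in Kohn's variational principle \cite{Ko}.

We now describe the setting. Let $X$ be a connected manifold of odd dimension $d\geq5$, with compact and possibly empty boundary, which outside a compact set is the exterior of a ball of $\R^d$. Let $g$ be a smooth Lorentzian metric on $\R_t\times X$, independent of $t$, for which $dt$ is timelike. If $\partial X\neq\emptyset$, we require $\R\times\partial X$ to be spacelike, with future directed causal vectors pointing outwards, as is the case inside a black hole. For $F\in C_0^\infty(\R\times X)$, the equation
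\begin{equation}\label{wave}
-\Box_g\phi=F
\end{equation}
then has a unique smooth solution vanishing for $t\ll0$, the forward solution. Cutting off in time reduces the Cauchy problem with data in $C_0^\infty(X)$ to \eqref{wave}.

Write $r=|x|$, let $\eta=-dt^2+dx^2$, and let $S^m$ be the space of smooth functions with $\partial_x^\alpha u=\CO(\<x\>^{m-|\alpha|})$ for all $\alpha$. We use the same notation for functions defined only for large $r$. The metric is supposed to be asymptotically flat,
\begin{equation}\tag{H1}\label{H1}
g-\eta\in S^{-m}\quad\text{for some }m>1,
\end{equation}
and vacuum near infinity,
\begin{equation}\tag{H2}\label{H2}
{\rm Ric}(g)=0\quad\text{for large }r .
\end{equation}
We shall see that $g(\partial_t,\partial_t)=-1+\mu r^{2-d}+o(r^{2-d})$ for some constant $\mu$, the mass parameter. As in all general results on tails, some weak decay has to be known beforehand. We assume that, for every compact $K\subset X$ and $s\in\N$, there is $M\in\N$ such that
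\begin{equation}\tag{H3}\label{H3}
\Vert\phi\Vert_{H^s(\R\times K)}\lesssim\Vert F\Vert_{H^M(\R\times X)}\qquad\text{whenever }\supp F\subset\R\times K .
\end{equation}
Any finite loss of derivatives is allowed. Throughout the paper,
\[
\rho=d-2,\qquad \nu=\frac{d-1}{2},\qquad N=3\rho=3d-6,
\]
and
\begin{equation}\label{const}
a_d=\frac{(2\rho)!}{(2\pi)^{\nu}(\rho!)^2(\rho!!)^2(3\rho)!!},\qquad
b_d=\frac{\rho^2(\rho+1)(2\rho+1)}{4(\rho-1)(2\rho-1)},\qquad C_d=N!\,a_db_d>0 .
\end{equation}

\begin{theorem}\sl\label{main}
Assume $d\geq5$ odd and \eqref{H1}--\eqref{H3}. Let $\phi$ be the forward solution of \eqref{wave}. For every compact $K\subset X$, $s\in\N$ and $\varepsilon>0$,
\begin{equation}\label{tail}
\big\Vert\phi(t,\cdot)-C_d\,\mu^2\,Q(F)\,t^{-(3d-5)}\big\Vert_{H^s(K)}\lesssim t^{-(3d-4)+\varepsilon},\qquad t\geq1 .
\end{equation}
Here $Q(F)$ is the flux of $u=\int\phi\,dt$ through any large sphere,
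\begin{equation}\label{flux}
Q(F)=-\int_{|x|=r}\ \sum_{i,j=1}^d|\det g|^{1/2}g^{ij}\,\frac{x_i}{r}\,\partial_ju\;dS ,
\end{equation}
and the linear form $Q$ is not identically zero.
\end{theorem}

The rate is therefore attained by generic sources as soon as $\mu\neq0$. For instance, $C_5=1344/\pi^2$ and the rate is $t^{-10}$ in six space-time dimensions.

\begin{corollary}\sl\label{cor}
Let $d\geq5$ be odd and $\mu>0$. Let $g$ be a Myers--Perry metric with mass parameter $\mu$ and sufficiently small rotation parameters, written in ingoing Kerr--Schild coordinates on $X=\{|x|\geq\mu^{1/\rho}/2\}$. Then \eqref{tail} holds, and $Q(F)$ is the integral of $F\,d{\rm vol}_g$ over the exterior of the black hole.
\end{corollary}

\begin{remark}\sl
Slow rotation is used only to verify \eqref{H3}. We make no claim about the validity of \eqref{H3} for rapidly rotating black holes, and we do not study the asymptotics at null infinity.
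\end{remark}

Let $P(z)=-e^{-zt}\Box_ge^{zt}$, acting on functions on $X$. A family of operators $T(z):C_0^\infty\to C^\infty$, $\re z>0$, is called \emph{tempered} if for every compact $K$ and every $s$ there is $M$ with
\[
\Vert T(z)f\Vert_{H^s(K)}\lesssim\<z\>^M\Vert f\Vert_{H^M},\qquad\supp f\subset K .
\]
We write $T(z)=\CO(|z|^\kappa)$ if $|z|^{-\kappa}T(z)$ satisfies these bounds for $|z|\leq1$. The forward solution operator is causal and commutes with time translations. By the Paley--Wiener theorem, \eqref{H3} thus amounts to the existence of a tempered holomorphic family $R(z)$ such that $\widehat\phi(z)=R(z)\widehat F(z)$, where $\widehat\phi(z)=\int e^{-zt}\phi\,dt$. Theorem \ref{main} will be derived from a description of this resolvent near $z=0$.

\begin{theorem}\sl\label{resolvent}
Assume $d\geq5$ odd and \eqref{H1}--\eqref{H3}. Then $(z\partial_z)^kR(z)$ is tempered for all $k\in\N$. There are continuous operators $T_j:C_0^\infty(X)\to C^\infty(X)$ such that, for all $\delta\in\,]0,1[$,
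\[
R(z)=\sum_{j=0}^Nz^jT_j+a_db_d\,\mu^2\,z^N\log z\;q(\cdot)\,1+\CO(|z|^{N+\delta}).
\]
Here $1$ is the constant function and $q(f)$ is the flux \eqref{flux} of $u=T_0f$.
\end{theorem}

The exponent $N=\rho+2\rho$ has a simple meaning. The free spectral measure vanishes to order $\rho$ at zero, and a perturbation of size $r^{-m}$ normally adds $m$ to this order. The metric has size $r^{-\rho}$, but its harmonic part does not count, and the rest has size $r^{-2\rho}$.

\section{The free resolvent}\label{s2}

The kernel of $(z^2-\Delta)^{-1}$ is $G(z,x-y)$, where
\begin{equation}\label{green}
G(z,x)=(2\pi)^{-d/2}(z/r)^{\rho/2}K_{\rho/2}(zr)=e^{-zr}\sum_{j=0}^{\nu-1}\gamma_jz^jr^{j-\rho},
\end{equation}
with constants $\gamma_j$. This function is entire in $z$, which is the spectral form of the strong Huygens principle. We call \emph{multipole} a finite linear combination of the functions $\partial_x^\alpha r^{-\rho}$. The next proposition shows that multipoles keep this regularity at first order, whereas $r^{-2\rho-2}$ destroys it.

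\begin{proposition}\sl\label{huygens}
Let $d\geq5$ be odd.

$i)$ For every multipole $H$ and all $\beta,\gamma\in\N^d$, the integral $\int_{r\geq1}H\,\partial_x^\beta G\,\partial_x^\gamma G\,dx$ extends from $\re z>0$ to an entire function.

$ii)$ The same is true of $\int_{r\geq1}r^{-2\rho-2}G^2\,dx-a_dz^N\log z$.
\end{proposition}

If $u$ is a series of functions homogeneous in $x$, of integer degrees bounded from below, we denote by $\res u$ the integral over the unit sphere of its component of degree $-d$.

\begin{lemma}\sl\label{log}
Let $u$ be a finite sum of terms $e^{-2zr}z^jv(x)$, with $j\in\N$ and $v$ smooth away from $0$ and homogeneous of integer degree $\leq-d$. Then $\int_{r\geq1}u\,dx+(\res u)\log z$ is entire, the residue being computed by expanding the exponential.
\end{lemma}

\begin{proof}
In polar coordinates we are reduced to $E_k(z)=\int_1^\infty e^{-2zr}r^{-k}dr$, $k\geq1$. From $E_1'=-e^{-2z}/z$ and $E_{k+1}'=-2E_k$, we see by induction that $E_k+\frac{(-2z)^{k-1}}{(k-1)!}\log z$ is entire. The factor in front of the logarithm is the coefficient of $r^{-1}$ in $e^{-2zr}r^{-k}$.
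\end{proof}

\begin{proof}[Proof of Proposition \ref{huygens}]
Let $G_e$ and $G_o$ be the even and odd parts of $G$ in $z$. As $\rho$ is odd, $K_{\rho/2}=\pm\frac\pi2(I_{-\rho/2}-I_{\rho/2})$. Hence $G_e$ is $r^{-\rho}$ times a power series in $z^2r^2$, and $G_o$ is $z^\rho$ times such a series.

$i)$ We may take $H=\partial_x^\alpha r^{-\rho}=r^{-\rho-\ell}Y(x/r)$, where $Y$ is a spherical harmonic of degree $\ell=|\alpha|$. By \eqref{green}, $\partial_x^\beta G$ is $e^{-zr}$ times a sum of homogeneous terms of degrees $\leq-\nu$. So Lemma \ref{log} applies, and we must show that the residue is zero. Since $G(z)=G(-z)+2G_o(z)$,
\[
H\,\partial^\beta G\,\partial^\gamma G=H\,\partial^\beta G(z)\,\partial^\gamma G(-z)+2H\,\partial^\beta G_e\,\partial^\gamma G_o+2H\,\partial^\beta G_o\,\partial^\gamma G_o .
\]
In the first term the exponentials cancel, and all degrees are at most $-\rho-2\nu=1-\rho-d$. This is less than $-d$ because $d\geq5$. The second term is a series of polynomials in $x$ multiplied by even powers of $r$. As $d$ is odd, its component of degree $-d$ is odd under $x\mapsto-x$ and has mean zero. The third term is $H$ times a power series in $x$. Its component of degree $-d$ is $H$ times a polynomial of degree $\ell-2$ (zero if $\ell<2$), and such a polynomial is orthogonal to $Y$ on the sphere.

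$ii)$ The residue of $r^{-2\rho-2}G^2$ is $|{\mathbb S}^{d-1}|(2\pi)^{-d}z^{3\rho}$ times the coefficient of $y^{2\rho}$ in $K_{\rho/2}(y)^2$. The even part of this last function is
\[
-\frac{\pi^2}{2}I_{\rho/2}(y)I_{-\rho/2}(y)=-\frac{\pi^2}{2}\sum_{k\geq0}\frac{(2k)!\,(y/2)^{2k}}{(k!)^2\,\Gamma(k+1+\rho/2)\,\Gamma(k+1-\rho/2)} .
\]
Take $k=\rho$, and use $\Gamma(1+3\rho/2)\Gamma(1+\rho/2)=\pi2^{-2\rho-1}(3\rho)!!\,\rho!!$ and $|{\mathbb S}^{d-1}|=2(2\pi)^\nu/\rho!!$. The residue equals $-a_dz^N$, and Lemma \ref{log} concludes.
\end{proof}

All other integrals will be treated by power counting. Let $\CA^{w,k}$ be the space of functions $u(z,x)$, entire in $z$ and smooth in $x\in\R^d$, such that
\[
|\partial_x^\alpha u|\lesssim\<x\>^{-w-|\alpha|}\big(1+|z|\<x\>\big)^{w-k+|\alpha|}
\]
on the union of the sets $\{|z|\<x\>\leq4\}$ and $\{\re z\geq0,\ |z|\leq1\}$. These spaces decrease in each index, the indices add under products, and $S^{-k}\subset\CA^{k,k}$. Multiplication by $z$ and differentiation in $x$ send $\CA^{w,k}$ to $\CA^{w+1,k}$. Away from $x=0$ we have $G\in\CA^{\rho,\nu}$. By Cauchy's inequalities, the coefficient of $z^j$ in an element of $\CA^{w,k}$ belongs to $S^{j-w}$.

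\begin{lemma}\sl\label{count}
Let $\kappa>0$, $\kappa\notin\N$. If $u$ is holomorphic in $z$ and $\CO(\<x\>^{-\kappa-d})$ on $\{|z|\<x\>\leq4\}$, then $\int_{|z|r\leq1}u\,dx$ is a polynomial in $z$ plus $\CO(|z|^\kappa)$ for $|z|\leq1$. If $u\in\CA^{\kappa+d,k}$ with $k>d$, the same holds for $\int_{\R^d}u\,dx$ when $\re z\geq0$.
\end{lemma}

\begin{proof}
Let $J=\lceil\kappa\rceil$. For $|z|r\leq1$, Cauchy's inequalities give $u=\sum_{j<J}z^ju_j+\CO(|z|^J\<x\>^{J-\kappa-d})$ with $u_j=\CO(\<x\>^{j-\kappa-d})$. The integral of the remainder over $|z|r\leq1$ is $\CO(|z|^\kappa)$, and so is the integral of $z^ju_j$ over $|z|r\geq1$. For the second assertion, integrate the bound $|u|\lesssim|z|^{\kappa+d-k}r^{-k}$ over $|z|r\geq1$.
\end{proof}

From now on $\delta\in\,]0,1[$ is fixed. The notation $A(z)\equiv B(z)$ means that $A-B$ is a polynomial plus $\CO(|z|^{N+\delta})$ for $\re z>0$, $|z|\leq1$. As $N+d=4\rho+2$, Lemma \ref{count} gives
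\begin{equation}\label{negl}
\int_{\R^d}u\,dx\equiv0\qquad\text{for }u\in\CA^{4\rho+2+\delta,\,d+1}.
\end{equation}

\section{The metric near infinity}\label{s3}

Here we use the vacuum equations to compare $g$ with the Schwarzschild--Tangherlini metric
\[
g_S=-(1-\mu\hat r^{-\rho})\,dt^2+(1-\mu\hat r^{-\rho})^{-1}d\hat r^2+\hat r^2d\omega^2 .
\]
The argument is of a classical type; see \cite{BS} for $d=3$. Repeated indices $i,j$ are summed from $0$ to $d$, with $x^0=t$.

\begin{proposition}\sl\label{metric}
Assume \eqref{H1} and \eqref{H2}. There are $\mu\in\R$, a change of coordinates $x^j\mapsto x^j+\psi^j(x)$ for $g$, with $\psi^j$ symbols of negative order, and a radial change of coordinates for $g_S$, with $\hat r-r\in S^{1-\rho}$, after which the following holds for large $r$.

$i)$ $\Box_g=g^{ij}\partial_i\partial_j$ and $\Box_{g_S}=g_S^{ij}\partial_i\partial_j$.

$ii)$ The matrices $h=g^{-1}-\eta^{-1}$ and $h_S=g_S^{-1}-\eta^{-1}$ are in $S^{-\rho}$, and $h-h_S\in S^{-\rho-1}$.

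$iii)$ There are matrices of multipoles $H\in S^{-\rho}$ and $H'\in S^{-\rho-1}$ with
\[
h-H\in S^{-2\rho+1-\delta},\qquad h-h_S-H'\in S^{-2\rho-\delta}.
\]
\end{proposition}

We need two standard properties of the Laplacian, see \cite{Me}.

\begin{lemma}\sl\label{laplace}
$i)$ Let $0<k<\rho$. An operator $\Delta+\sum_{1\leq|\alpha|\leq2}c_\alpha\partial_x^\alpha$, with each $c_\alpha$ in a small enough neighbourhood of $0$ in $S^{|\alpha|-2}$, is an isomorphism from $S^{-k}$ to $S^{-k-2}$.

$ii)$ Let $k>0$, $k\notin\N$. If $u$ is a symbol of negative order and $\Delta u\in S^{-k-2}$, then for large $r$ the function $u$ is the sum of a multipole and an element of $S^{-k}$.
\end{lemma}

\begin{proof}
For $0<k<\rho$, the Newton potential inverts $\Delta$ between the scale invariant weighted H\"older spaces $C^{2,1/2}_{-k}$ and $C^{0,1/2}_{-k-2}$. A Neumann series and Schauder estimates on dyadic annuli give $i)$. For $ii)$, extend $u$ smoothly to $\R^d$ and write it as the Newton potential of $\Delta u$. On $|y|\leq|x|/2$, replace $|x-y|^{-\rho}$ by the terms of degree $<k-\rho$ of its Taylor series in $y$. The corresponding moments of $\Delta u$ converge, and they produce the multipole. What is left is $\CO(r^{-k})$, and is a symbol by Schauder estimates.
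\end{proof}

\begin{proof}[Proof of Proposition \ref{metric}]
Cut off $g-\eta$ radially to a far away region, to get a metric $g'$ on $\R^{1+d}$ which is close to $\eta$ and equal to $g$ near infinity. Since $\Box_{g'}x^j\in S^{-m-1}$ and $m>1$, Lemma \ref{laplace} $i)$ provides symbols $\psi^j(x)$ of negative order with $\Box_{g'}(x^j+\psi^j)=0$. Near infinity these functions are wave coordinates. In them $g$ is still stationary, \eqref{H1} holds, and $\Box_g=g^{ij}\partial_i\partial_j$.

In wave coordinates the vacuum equations read
\begin{equation}\label{einstein}
\Delta h=-h^{ij}\partial_i\partial_jh+B(h)(\nabla h,\nabla h),
\end{equation}
where $B(h)$ is a universal quadratic map depending smoothly on $h$. If $h\in S^{-k}$, the right hand side is in $S^{-2k-2}$. Repeated use of Lemma \ref{laplace} $ii)$ therefore gives $h\in S^{-\rho}$, and one more use gives the first part of $iii)$. In particular $h-Ar^{-\rho}\in S^{-\rho-1}$ for a constant symmetric matrix $A$. The leading term of the gauge condition $\partial_i(|\det g|^{1/2}g^{ij})=0$ is
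\[
A^{ij}=\tfrac12\eta^{ij}\tr_\eta A\qquad\text{for }1\leq i\leq d,\ 0\leq j\leq d .
\]
It follows that $\tr_\eta A=2A^{00}/\rho$, so that $A$ is determined by the number $\mu:=-A^{00}$.

Apply the same construction to $g_S$ with this $\mu$, using $k=\rho-1$ in Lemma \ref{laplace} $i)$. By uniqueness, it leaves $t$ unchanged and commutes with rotations, so it is radial and $\hat r-r\in S^{1-\rho}$. As $g_S^{00}=-(1-\mu\hat r^{-\rho})^{-1}$, the matrix $A$ is the same for $g_S$ as for $g$. This gives $ii)$. Subtracting the equations \eqref{einstein} for $h$ and $h_S$, we get $\Delta(h-h_S)\in S^{-2\rho-3}$, and Lemma \ref{laplace} $ii)$ completes the proof of $iii)$.
\end{proof}

By cutting off the $\psi^j$, we can make the change of coordinates global and equal to the identity over any given compact subset of $X$, with $dt$ still timelike. It affects neither \eqref{H3} nor the flux \eqref{flux}. We work in the new coordinates until the end of Section \ref{s5}. With the convention $\partial_0=z$, and with $P_S(z)$ the operator associated with $g_S$, we have for large $r$
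\begin{equation}\label{split}
P(z)=z^2-\Delta-h^{ij}\partial_i\partial_j=P_S(z)-(h-h_S)^{ij}\partial_i\partial_j .
\end{equation}

On radial functions, $P_S(z)$ is conjugate to the free operator up to a term quadratic in $\mu$. This is the computation behind the prediction of \cite{BCR}. Define $r_*$ by $d\hat r=(1-\mu\hat r^{-\rho})\,dr_*$ and $r_*-\hat r\to0$ at infinity, so that $r_*-r\in S^{1-\rho}$.

\begin{lemma}\sl\label{radial}
Let $G_S=(r_*/\hat r)^\nu\,G(z,r_*x/r)$. For large $r$, we have $G_S-G\in\CA^{2\rho,\nu}$ and
\[
P_S(z)G_S=VG_S,\qquad\text{where}\quad V+b_d\,\mu^2r^{-2\rho-2}\in S^{-3\rho-2}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $r_*/\hat r-1\in S^{-\rho}$, $r_*-r\in S^{1-\rho}$, $\partial_rG\in\CA^{\rho+1,\nu}$ and Taylor's formula. On radial functions,
\[
P_S(z)=(1-\mu\hat r^{-\rho})^{-1}\hat r^{-\nu}\Big(z^2-\partial_{r_*}^2+\hat r^{-\nu}\big(\partial_{r_*}^2\hat r^\nu\big)\Big)\hat r^\nu .
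\]
With $\Lambda=\partial_{r_*}^2-\nu(\nu-1)r_*^{-2}$, the free equation is $(z^2-\Lambda)(\hat r^\nu G_S)=0$. Hence $P_SG_S=VG_S$ with $V=(1-\mu\hat r^{-\rho})^{-1}\hat r^{-\nu}\Lambda(\hat r^\nu)$. Now $\hat r/r_*$ is a convergent power series in $y=\mu r_*^{-\rho}$, and the differential equation gives
\[
\frac{\hat r}{r_*}=1+\frac{y}{\rho-1}-\frac{\rho\,y^2}{(\rho-1)(2\rho-1)}+\cdots,\qquad
\Big(\frac{\hat r}{r_*}\Big)^\nu=1+\frac{\nu y}{\rho-1}-\frac{\nu(2\rho+1)\,y^2}{4(\rho-1)(2\rho-1)}+\cdots .
\]
Since $2\nu=\rho+1$, the operator $\Lambda$ annihilates $r_*^\nu$ and $r_*^{\nu-\rho}$, and $\Lambda r_*^{\nu-2\rho}=2\rho^2r_*^{\nu-2\rho-2}$. This yields the constant $b_d$ of \eqref{const}.
\end{proof}

\section{Resolvent estimates for a small perturbation}\label{s4}

Fix $\chi\in C_0^\infty(\{|x|<2\})$ equal to $1$ near $\{|x|\leq1\}$, and set
\begin{equation}\label{gone}
g_1=\eta+\big(1-\chi(x/L)\big)(g-\eta).
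\end{equation}
For large $L$ this is a stationary metric on $\R^{1+d}$, and $g_1-\eta\to0$ in $S^{-2}$ as $L\to\infty$. We fix $L$ large and denote by $P_1(z)$ and $R_1(z)$ the corresponding operator and resolvent. The conserved energy of $g_1$ is positive. So, for $\re z>0$, $R_1(z)$ is the inverse of $P_1(z):H^2\to L^2$, and commutation with $x$ and $\partial_x$ shows that it preserves the Schwartz space. For the bilinear pairing
\[
\<u,v\>=\int_{\R^d}uv\,|\det g_1|^{1/2}dx,
\]
the transpose of $P_1(z)$ is $P_1(-z)$. This section establishes Theorem \ref{resolvent} for $g_1$.

\begin{proposition}\sl\label{small}
The families $(z\partial_z)^kR_1(z)$ are tempered, and
\[
R_1(z)\equiv a_db_d\,\mu^2z^N\log z\;\<\,\cdot\,,1\>\,1 .
\]
\end{proposition}

We start with rough bounds, which use only that $g_1-\eta$ is small in $S^{-2}$. Put
\[
\Vert u\Vert_s=\sum_{|\alpha|\leq s}\Big(\big\Vert\<x\>^{-3/4}(z,\nabla)\partial_x^\alpha u\big\Vert_{L^2}+\big\Vert\<x\>^{-7/4}\partial_x^\alpha u\big\Vert_{L^2}\Big),\qquad
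\Vert f\Vert_s^*=\sum_{|\alpha|\leq s}\big\Vert\<x\>^{3/4}\partial_x^\alpha f\big\Vert_{L^2}.
\]

\begin{lemma}\sl\label{rough}
Uniformly for $\re z>0$, and with $M$ depending on $s$,
\begin{equation}\label{LE}
\Vert R_1(z)f\Vert_0\lesssim\Vert f\Vert_0^*,\qquad\Vert R_1(z)f\Vert_s\lesssim\<z\>^M\Vert f\Vert_s^* .
\end{equation}
Moreover $(z\partial_z)^kR_1(z)$ is tempered for all $k$.
\end{lemma}

\begin{proof}
The local energy estimate for small asymptotically flat perturbations of $\eta$, proved in \cite{MS} and \cite{MT}, states that forward solutions satisfy
\[
\big\Vert\<x\>^{-3/4}\partial_{t,x}\phi\big\Vert_{L^2(\R^{1+d})}+\big\Vert\<x\>^{-7/4}\phi\big\Vert_{L^2(\R^{1+d})}\lesssim\big\Vert\<x\>^{3/4}\Box_{g_1}\phi\big\Vert_{L^2(\R^{1+d})}.
\]
By the Paley--Wiener theorem this is the first inequality. The second follows from the ellipticity of $P_1(0)$.

Let $Z=z\partial_z-x\cdot\nabla$. Then $[Z,P_1]=2P_1+W$, where $W$ is a sum of monomials of degree one or two in $(z,\partial_x)$ with coefficients in $S^{-2}$. Operators of this form are stable under commutation with $Z$, and $\Vert Wu\Vert_s^*\lesssim\<z\>\Vert u\Vert_{s+1}$. For $u=R_1(z)f$ with $f\in C_0^\infty$, we obtain
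\[
P_1Z^ku=(Z-2)^kf+\sum_{j<k}W_{jk}Z^ju ,
\]
with $W_{jk}$ of the same form. By \eqref{LE} and induction, $\Vert Z^ku\Vert_s\lesssim\<z\>^M\Vert f\Vert_{H^M}$ for $f$ supported in a fixed compact set. It remains to write $z\partial_z=Z+x\cdot\nabla$.
\end{proof}

Next we introduce approximate outgoing solutions. Let $\zeta\in C^\infty(\R^d)$ vanish on a large ball and equal $1$ near infinity, and define
\[
\Psi_0=\zeta G_S,\qquad\Psi_\beta=\zeta\,\partial_x^\beta G\quad\text{for }\beta\in\N^d\setminus\{0\}.
\]
Thus $\Psi_\beta\in\CA^{\rho+|\beta|,\nu}$. By \eqref{split} and Lemma \ref{radial}, for large $r$,
\begin{equation}\label{PPsi}
P_1(z)\Psi_0=VG_S-(h-h_S)^{ij}\partial_i\partial_jG_S,\qquad P_1(z)\Psi_\beta=-h^{ij}\partial_i\partial_j\partial_x^\beta G\quad(\beta\neq0).
\end{equation}
As $P_S$ is even in $z$, these formulas hold for $P_1(-z)\Psi_\beta(z)$ with $\partial_0=-z$. Proposition \ref{metric} $ii)$ then gives
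\begin{equation}\label{error}
P_1(\pm z)\Psi_\beta(z)\in\CA^{2\rho+3,\,\nu+\rho}\qquad\text{for all }\beta .
\end{equation}
With $\zeta G$ in place of $\Psi_0$, the first index would only be $2\rho+2$, which is too small for what follows.

\begin{lemma}\sl\label{born}
We have $\<P_1(z)\Psi_0,\Psi_0\>\equiv-a_db_d\,\mu^2z^N\log z$, and $\<P_1(z)\Psi_\beta,\Psi_\gamma\>\equiv0$ if $(\beta,\gamma)\neq(0,0)$.
\end{lemma}

\begin{proof}
Integrals over bounded regions are entire, so we may use \eqref{PPsi}. The two functions
\[
h^{ij}(\partial_i\partial_j\partial_x^\beta G)\,\Psi_\gamma\,|\det g_1|^{1/2}\quad(\beta\neq0),\qquad (h-h_S)^{ij}(\partial_i\partial_jG_S)\,\Psi_\gamma\,|\det g_1|^{1/2}
\]
belong to $\CA^{3\rho+3,\,\rho+2\nu}$, and $\rho+2\nu\geq d+1$. Replace in them $|\det g_1|^{1/2}$ by $1$, each $G_S$ by $G$, $h$ by $H$, and $h-h_S$ by $H'$. By Proposition \ref{metric} and Lemma \ref{radial}, the error made in each replacement has a first index larger by at least $\rho-1+\delta$. It is thus negligible by \eqref{negl}. What remains is a sum of integrals as in Proposition \ref{huygens} $i)$, multiplied by powers of $z$, and is entire.

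The only other term is $VG_S\Psi_\gamma|\det g_1|^{1/2}\in\CA^{4\rho+2+|\gamma|,\,d+1}$, which occurs when $\beta=0$. It is negligible if $\gamma\neq0$. If $\gamma=0$, it equals $-b_d\mu^2r^{-2\rho-2}G^2$ up to a negligible term, and we apply Proposition \ref{huygens} $ii)$.
\end{proof}

A source is matched to the $\Psi_\beta$ by solving zero energy problems. Let $\sigma=2\rho+3/4$.

\begin{lemma}\sl\label{match}
Let $f\in C_0^\infty(\R^d)$ and choose a sign. There are polynomials $c_\beta(z)$, $|\beta|\leq\rho$, and symbols $w_j\in S^{j-\sigma}$, $0\leq j\leq2\rho$, depending linearly and continuously on $f$, such that
\[
f-P_1(\pm z)\Big(\sum_\beta c_\beta(z)\Psi_\beta(z)+\sum_jz^jw_j\Big)
\]
is divisible by $z^{2\rho+1}$. Moreover $c_0(0)=\<f,1\>$.
\end{lemma}

\begin{proof}
Let $0\leq j\leq2\rho$ and $p\in S^{j-\sigma-2}$. We first claim that
\begin{equation}\label{static}
p=P_1(0)\Big(\sum_{|\beta|\leq\rho}c_{\beta,j}\Psi_\beta(0)+w_j\Big)
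\end{equation}
for some constants $c_{\beta,j}$ and some $w_j\in S^{j-\sigma}$. Lemma \ref{laplace} $i)$ gives $v\in S^{-3/4}$ with $P_1(0)v=p$. Suppose more generally that $v\in S^{-k}$ and $P_1(0)v\in S^{j-\sigma-2}$, where $k\in3/4+\N$ and $k<\sigma-j$. Then $\Delta v\in S^{-k-3}$. By Lemma \ref{laplace} $ii)$, $v$ is equal modulo $S^{-k-1}$ to a combination of the $\partial_x^\beta G(0,x)$ with $\rho+|\beta|=k+1/4$. Subtract the same combination of the $\Psi_\beta(0)$. The new function $v$ is in $S^{-k-1}$, and $P_1(0)v$ is still in $S^{j-\sigma-2}$ by \eqref{error}. After finitely many steps we reach \eqref{static}.

We now remove the Taylor coefficients one at a time. Assume that the current error is divisible by $z^j$, and that its coefficient of $z^i$ is in $S^{i-\sigma-2}$ for all $i$. This is true at the start, with $j=0$ and error $f$. Apply \eqref{static} to the coefficient of $z^j$, and subtract $z^jP_1(\pm z)(\sum c_{\beta,j}\Psi_\beta(z)+w_j)$. By \eqref{error}, the new error has the same properties with $j+1$ in place of $j$.

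Finally, pair \eqref{static} for $j=0$, $p=f$ with the constant $1$ and use the divergence theorem. The flux at infinity is $1$ for $\Psi_0(0)$, and is $0$ for the other terms, which are in $S^{-\rho-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
In view of Lemma \ref{rough}, only the expansion has to be proved. Let $\re z>0$, $|z|\leq1$ and $f^\pm\in C_0^\infty(\R^d)$. Apply Lemma \ref{match} to $f^\pm$ with the sign $\pm$, and call the two resulting sums $\Psi^\pm$ and $w^\pm$. Set
\[
p^\pm=f^\pm-P_1(\pm z)\Psi^\pm\in\CA^{\sigma+2,\,\nu+\rho}.
\]
Then $R_1f^+=\Psi^++R_1p^+$, and transposition gives
\begin{equation}\label{sandwich}
\<R_1f^+,f^-\>=\<\Psi^+,f^-\>+\<f^+,\Psi^-\>-\<P_1(z)\Psi^+,\Psi^-\>+\<R_1p^+,p^-\>.
\end{equation}
This plays the role of the formula $R=R_0+R_0VR_0+R_0VRVR_0$ in \cite{BH}. The first two terms are entire. By Lemmas \ref{born} and \ref{match},
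\begin{equation}\label{third}
-\<P_1(z)\Psi^+,\Psi^-\>\equiv a_db_d\,\mu^2\<f^+,1\>\<f^-,1\>\,z^N\log z .
\end{equation}

Let us show that the last term of \eqref{sandwich} is $\equiv0$. Put $\widetilde w^\pm=\chi(|z|x)w^\pm$ and $e^\pm=p^\pm-P_1(\pm z)\widetilde w^\pm$. As before,
\begin{equation}\label{last}
\<R_1p^+,p^-\>=\<\widetilde w^+,p^-\>+\<e^+,\widetilde w^-\>+\<R_1e^+,e^-\>.
\end{equation}
The function $\widetilde w^+p^-+e^+\widetilde w^-$ is supported in $|z|r\leq2$ and is $\CO(\<x\>^{-2\sigma-2})$. For $|z|r\leq1$ it coincides with $w^+p^-+(p^+-P_1(z)w^+)w^-$, which is holomorphic in $z$ and obeys the same bound on $|z|\<x\>\leq4$. We apply Lemma \ref{count} with $\kappa=2\sigma+2-d=N+3/2$. Since the region $1\leq|z|r\leq2$ contributes $\CO(|z|^\kappa)$, the sum of the first two terms of \eqref{last} is $\equiv0$.

By Lemma \ref{match} and the Schwarz lemma,
\[
|e^\pm|\lesssim(|z|\<x\>)^{2\rho+1}\<x\>^{-\sigma-2}=|z|^{2\rho+1}\<x\>^{-7/4}\qquad\text{for }|z|r\leq1,
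\]
while $|e^\pm|\lesssim|z|^{\sigma+2}(|z|r)^{-\nu-\rho}$ for $|z|r\geq1$. Each region gives $\Vert e^\pm\Vert_0^*\lesssim|z|^{2\rho+2-d/2}=|z|^{N/2+1}$. The first inequality in \eqref{LE} now yields
\[
|\<R_1e^+,e^-\>|\lesssim|z|^{-1}\Vert e^+\Vert_0^*\,\Vert e^-\Vert_0^*\lesssim|z|^{N+1}.
\]
Thus $\<R_1f^+,f^-\>$ is $\equiv$ to the right hand side of \eqref{third}.

For $f^\pm$ supported in a fixed compact set, the coefficients of the polynomial and the remainder are bounded by $\Vert f^+\Vert_{H^M}\Vert f^-\Vert_{H^M}$ for some $M$. We have therefore shown that
\[
R_1(z)f=\sum_{j=0}^Nz^ju_j+a_db_d\,\mu^2\<f,1\>\,z^N\log z+v(z),
\]
with $v(z)=\CO(|z|^{N+\delta})$ locally in a Sobolev space of negative order. Apply $P_1(z)$, use $P_1(0)1=0$, and identify the powers of $z$. This expresses $P_1(0)u_j$ in terms of $f$, $u_{j-1}$ and $u_{j-2}$. By interior elliptic estimates, the $u_j$ are smooth and depend continuously on $f$. It follows that $P_1(z)v(z)=\CO(|z|^{N+\delta})$ in every $H^s_{\rm loc}$, and the same estimates give this bound for $v(z)$.
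\end{proof}

\section{Proof of the main theorem}\label{s5}

We now pass from $R_1$ to $R$. The compact part of $X$ enters only through \eqref{H3}. Choose $\chi_0,\chi_1\in C_0^\infty(X)$ such that $\chi_0=1$ near the complement of $\{r>2L\}$ and $\chi_1=1$ near $\supp\chi_0$. Then $P=P_1$ on the support of $1-\chi_0$. Define the tempered families
\[
A(z)=1-\chi_0+R(z)[P(z),\chi_0],\qquad B(z)=1-\chi_1-[P(z),\chi_1]R(z).
\]
Uniqueness of forward solutions gives, after a Laplace transform,
\begin{gather}
(1-\chi_1)R(z)=R_1(z)B(z),\label{out}\\
R(z)P(z)v=v\qquad\text{for }v\in C_0^\infty(X)+(1-\chi_0)R_1(z)C_0^\infty(\R^d).\label{uniq}
\end{gather}
The following is a version of Vodev's identity \cite{Vo}.

\begin{lemma}\sl\label{vodev}
For $\re z,\re z'>0$,
\[
R(z)-R(z')=-R(z)\big(P(z)-P(z')\big)\chi_1R(z')+A(z)\big(R_1(z)-R_1(z')\big)B(z').
\]
\end{lemma}

\begin{proof}
Let $u=R(z')f$ and $w=(R_1(z)-R_1(z'))B(z')f$. By \eqref{out},
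\[
v:=u+(1-\chi_0)w=\chi_1u+(1-\chi_0)R_1(z)B(z')f ,
\]
and $R_1(z)B(z')f=w$ near $\supp\chi_0$. Since $P(z')\chi_1u+B(z')f=f$, we find
\[
P(z)v=f+\big(P(z)-P(z')\big)\chi_1u-[P(z),\chi_0]w .
\]
Now apply $R(z)$ and use \eqref{uniq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}]
Lemma \ref{vodev} implies
\[
z\partial_zR=-R\,(z\partial_zP)\chi_1R+A\,(z\partial_zR_1)\,B .
\]
In these products, consecutive resolvents are separated by differential operators with compact support. By induction and Lemma \ref{rough}, all the families $(z\partial_z)^kR$ are tempered.

Lemma \ref{vodev} and Proposition \ref{small} also show that $R(z)-R(z')=\CO(|z|+|z'|)$. So $R(z)$ has a limit $R(0)=T_0$, and we can let $z'\to0$. With
\[
D(z)=\big(R_1(z)-R_1(0)\big)B(0),\qquad E(z)=[P(z),\chi_0]D(z)-\big(P(z)-P(0)\big)\chi_1R(0),
\]
we obtain $R(z)=R(0)+(1-\chi_0)D(z)+R(z)E(z)$. Both $D$ and $E$ are $\CO(|z|)$, and $E(z)f$ is supported in $\supp\chi_1$. Iterating,
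\begin{equation}\label{iterate}
R(z)=\big(R(0)+(1-\chi_0)D(z)\big)\sum_{j=0}^NE(z)^j+\CO(|z|^{N+1}).
\end{equation}
As $B(0)f=P_1(0)(1-\chi_1)R(0)f$, the divergence theorem gives $\<B(0)f,1\>=q(f)$. By Proposition \ref{small},
\[
D(z)\equiv a_db_d\,\mu^2z^N\log z\;q(\cdot)\,1 .
\]
In \eqref{iterate}, a logarithmic term multiplied by a factor $\CO(|z|)$ is $\CO(|z|^{N+\delta})$. Hence
\[
R(z)\equiv a_db_d\,\mu^2z^N\log z\;q(\cdot)\,A(0)1 .
\]
Finally $[P(0),\chi_0]1=P(0)\chi_0$, so \eqref{uniq} gives $A(0)1=1-\chi_0+\chi_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider $v(z)=R(z)\widehat F(z)$ as a function with values in $H^s(K)$. By Theorem \ref{resolvent}, $(z\partial_z)^kv=\CO(\<z\>^{-\infty})$ for $0<\re z\leq1$ and all $k$. Moreover $v$ extends continuously to $\re z=0$, and smoothly away from $0$. Therefore
\[
\phi(t)=\frac1{2\pi}\int_\R e^{i\lambda t}v(i\lambda)\,d\lambda .
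\]
Let $\theta\in C_0^\infty(]-1/2,1/2[)$ equal $1$ near $0$. Integrations by parts show that $(1-\theta(\lambda))v(i\lambda)$ contributes $\CO(t^{-\infty})$. For $|\lambda|\leq1$,
\[
v(i\lambda)=\text{polynomial}+a_db_d\,\mu^2q(\widehat F(0))\,(i\lambda)^N\log(i\lambda)+w(\lambda),
\]
where $w=\CO(|\lambda|^{N+\delta})$ and $(\lambda\partial_\lambda)^kw=\CO(1)$ for all $k$. Interpolation on dyadic intervals gives $(\lambda\partial_\lambda)^kw=\CO(|\lambda|^{N+\delta'})$ for every $\delta'\in\,]0,\delta[$. The part of $\theta w$ localized at $|\lambda|\sim2^{-j}$ thus contributes $\CO(2^{-j(N+1+\delta')}\<2^{-j}t\>^{-N-2})$, and the sum over $j$ is $\CO(t^{-N-1-\delta'})$. The polynomial contributes $\CO(t^{-\infty})$.

On $t>0$, the inverse Laplace transform of $z^N\log z$ is $-\partial_t^Nt^{-1}$, which equals $N!\,t^{-N-1}$ because $N$ is odd. The cut-off $\theta$ changes this by $\CO(t^{-\infty})$. Since $\delta'$ is arbitrarily close to $1$, we get \eqref{tail} with $Q(F)=q(\widehat F(0))$. This is \eqref{flux}, because $\int\phi\,dt=R(0)\widehat F(0)$.

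It remains to see that $q\neq0$. Take $f\in C_0^\infty(\R^d\setminus\{0\})$ of integral $1$, and let $f_n=n^{-d}f(\cdot/n)$. For large $n$, \eqref{uniq} gives $R(0)f_n=A(0)R_1(0)f_n$, whence
\[
q(f_n)=\<f_n,1\>+q\big([P(0),\chi_0]R_1(0)f_n\big).
\]
As $\Vert f_n\Vert_s^*\to0$ for all $s$, the last term tends to $0$ by \eqref{LE}. So $q(f_n)\to1$.
\end{proof}

\section{Slowly rotating Myers--Perry black holes}\label{s6}

To obtain Corollary \ref{cor} we have to check \eqref{H3}. For this we assemble known microlocal estimates, in the way this is done for the Kerr metric in \cite{HHV} and \cite{Hi}. The estimates quoted below hold in any dimension.

Let $g_a$, $a\in\R^\nu$, be the Myers--Perry metrics with mass parameter $\mu$. In ingoing Kerr--Schild coordinates \cite{MP}, $g_a-\eta\in S^{-\rho}$ depends smoothly on small $a$, and $g_0=\eta+\mu r^{-\rho}(dt+dr)^2$. The geometric assumptions of the introduction, \eqref{H1} and \eqref{H2} are satisfied. The event horizon $\R\times\Sigma_a$ is a Killing horizon with positive surface gravity. Its generator is $\partial_t+\Phi_a$, where the Killing field $\Phi_a$ is a combination of rotations.

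\begin{proposition}\sl\label{MP}
The metric $g_a$ satisfies \eqref{H3} for $|a|$ small enough.
\end{proposition}

\begin{proof}
For $a=0$, \eqref{H3} follows from the integrated local energy decay of \cite{Sc} (see also \cite{LM}) and the red-shift estimates of \cite{DR}. Write $P^a$ for the operator associated with $g_a$, and $R_1^a$ for the resolvent of the metric \eqref{gone} built from $g_a$. Lemma \ref{rough} holds for $R_1^a$, uniformly in $a$. Fix $\chi_0,\chi_1$ as in Section \ref{s5}, a compact neighbourhood $K=\{r\leq r_0\}$ of $\supp\chi_1$, and a much larger set $K'$ of the same form.

Let $\re z>0$, $u\in H^\infty(X)$, and suppose that $f=P^a(z)u$ is supported in $K$. Then
\begin{equation}\label{far}
(1-\chi_1)u=R_1^a(z)p,\qquad p=(1-\chi_1)f-[P^a(z),\chi_1]u ,
\end{equation}
so that $\Vert u\Vert_{H^1(K')}\lesssim\Vert f\Vert_{L^2}+\<z\>\Vert u\Vert_{H^1(K)}$. We shall prove that, for $a$ in a neighbourhood of $0$ independent of $s\geq1$,
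\begin{gather}
\Vert u\Vert_{H^s(K)}\lesssim\<z\>^M\big(\Vert f\Vert_{H^{s-1}(K')}+\Vert u\Vert_{L^2(K')}\big),\label{reg}\\
\Vert u\Vert_{L^2(K')}\lesssim\<z\>^M\Vert f\Vert_{H^M}.\label{low}
\end{gather}
Each inequality follows from energy estimates when $\re z$ is large, so we may assume that $\re z$ is bounded.

\emph{The flow.} With $\hbar=\<\im z\>^{-1}$, the semiclassical operator $\hbar^2P^a(z)$ has a real principal symbol, whose bicharacteristics are the null geodesics. We view them in the fibre-compactified cotangent bundle of $X$. Let $\mathcal L$ be the conormal bundle of $\Sigma_a$ at fibre infinity, and $\mathcal T$ the trapped set. As the surface gravity is positive, $\mathcal L$ is a radial source for the future directed flow. For $a=0$, the radial motion is governed by the potential $r^{-2}(1-\mu r^{-\rho})$, whose only critical point is a nondegenerate maximum at $r^\rho=d\mu/2$. Hence $\mathcal T$ is symplectic and $k$-normally hyperbolic for every $k$, with stable and unstable manifolds of codimension one. Towards the past, each bicharacteristic tends to $\mathcal L$, to $\mathcal T$ or to $r=\infty$. Those at fibre infinity tend to $\mathcal L$, and no bicharacteristic outside $\mathcal T$ tends to $\mathcal T$ in both directions. These properties persist for small $a$, by compactness and the structural stability of $k$-normally hyperbolic trapping, see \cite{WZ}.

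\emph{The estimates.} We use the following microlocal bounds. Each holds up to a polynomially large multiple of a norm of $f$, and up to a local norm of $u$ multiplied by a prescribed power of $\hbar$. They come from positive commutator arguments which are uniform for small $a$.
\begin{itemize}
\item[(a)] The function $u$ is controlled off the characteristic set, and control propagates along bicharacteristics \cite[Appendix E]{DZ}. Inside the horizon, where $r$ is a time function, energy estimates extend it up to $\partial X$ \cite{Va}.
\item[(b)] For $s>1/2$ and $\re z\geq0$, $u$ is controlled in $H^s$ near the source $\mathcal L$, without any control elsewhere \cite{Va}, \cite[Appendix E]{DZ}.
\item[(c)] As $\hbar\to0$, an outgoing function such as \eqref{far} is controlled at the incoming points with $r$ large \cite{VZ}, \cite{Va2}.
\item[(d)] As $\hbar\to0$ with $\re z\geq0$, control on the stable manifold of $\mathcal T$ away from $\mathcal T$ gives control near $\mathcal T$, with the loss of a fixed power of $\hbar$ \cite{WZ}, \cite{Dy}, \cite[Section 4]{HV}.
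\end{itemize}
Bounded parts of phase space are controlled by $\Vert u\Vert_{L^2(K')}$. So (a) and (b), used at fibre infinity, give \eqref{reg}, both for bounded and for large $z$. For large $|z|$, we start from (b) and (c), propagate to the stable manifold of $\mathcal T$, apply (d), and propagate again. This covers all of phase space over $K$ and gives
\[
\Vert u\Vert_{H^1(K)}\lesssim|z|^M\Vert f\Vert_{L^2}+|z|^{-2}\Vert u\Vert_{H^1(K')}.
\]
By \eqref{far} the last term can be absorbed. This proves \eqref{low} for $|z|\geq C$, with $C$ independent of $a$.

\emph{Bounded frequencies.} For $|z|\leq C$, let $w=(R_1^0(z)-R_1^a(z))p$. The resolvent identity and \eqref{LE} give $\Vert w\Vert_{H^s(K')}\lesssim|a|\,\Vert p\Vert_{H^{s+1}}$. As in the proof of Lemma \ref{vodev}, the function $v=u+(1-\chi_0)w$ satisfies
\[
P^0(z)v=f+\big(P^0(z)-P^a(z)\big)\chi_1u-[P^0(z),\chi_0]w ,
\]
and \eqref{uniq} applies to it for the metric $g_0$. From \eqref{H3} for $g_0$ we get, for some fixed $M$,
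\[
\Vert u\Vert_{L^2(K')}\lesssim\Vert f\Vert_{H^M}+|a|\,\Vert u\Vert_{H^M(K)} .
\]
For small $a$, \eqref{reg} with $s=M$ absorbs the last term, and \eqref{low} follows.

\emph{Conclusion.} The estimates (a) and (b) also apply to $u\in H^1$ with $f\in L^2$ of arbitrary support, and they show that $u$ is smooth if $f$ is. Together with \eqref{far}, they imply that
\[
P^a(z):\{u\in H^1(X);\ P^a(0)u\in L^2(X)\}\longrightarrow L^2(X)
\]
is semi-Fredholm for $\re z>0$. This operator is invertible for large $\re z$, so its index is zero. It is injective by \eqref{low} and \eqref{far}. Its inverse $R^a(z)$ is therefore holomorphic in $\re z>0$, and \eqref{reg}--\eqref{low} give the tempered bounds on $K$. They extend to all compact sets by \eqref{far} and the formula
\[
R^a=R^a\chi_1+\big(1-\chi_0+R^a[P^a,\chi_0]\big)R_1^a(1-\chi_1).
\]
This is equivalent to \eqref{H3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
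Theorem \ref{main} applies by Proposition \ref{MP}. The stationary function $u=\int\phi\,dt$ solves $-\Box_gu=\int F\,dt$. Its flux through the horizon per unit time is $\pm\int_{\Sigma_a}\Phi_au\,dA$, which vanishes because $\Phi_a$ preserves the area form $dA$ of $\Sigma_a$. The divergence theorem between $\Sigma_a$ and a large sphere gives the stated value of $Q(F)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAG}
Y.~Angelopoulos, S.~Aretakis, and D.~Gajic, \emph{Late-time tails and mode coupling of linear waves on Kerr spacetimes}, Adv. Math. \textbf{417} (2023), 108939.

\bibitem{BS}
R.~Beig and W.~Simon, \emph{The stationary gravitational field near spatial infinity}, Gen. Relativity Gravitation \textbf{12} (1980), 1003--1013.

\bibitem{BCR}
P.~Bizo\'n, T.~Chmaj, and A.~Rostworowski, \emph{Anomalously small wave tails in higher dimensions}, Phys. Rev. D \textbf{76} (2007), 124035.

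\bibitem{BH}
J.-F. Bony and D.~H\"afner, \emph{Improved local energy decay for the wave equation on asymptotically Euclidean odd dimensional manifolds in the short range case}, J. Inst. Math. Jussieu \textbf{12} (2013), 635--650.

\bibitem{CYDL}
V.~Cardoso, S.~Yoshida, \'O.~Dias, and J.~Lemos, \emph{Late-time tails of wave propagation in higher dimensional spacetimes}, Phys. Rev. D \textbf{68} (2003), 061503.

\bibitem{CLSY}
E.~Ching, P.~Leung, W.~Suen, and K.~Young, \emph{Wave propagation in gravitational systems: late time behavior}, Phys. Rev. D \textbf{52} (1995), 2118--2132.

\bibitem{DR}
M.~Dafermos and I.~Rodnianski, \emph{Lectures on black holes and linear waves}, Evolution equations, Clay Math. Proc., vol.~17, Amer. Math. Soc., 2013, 97--205.

\bibitem{DSS}
R.~Donninger, W.~Schlag, and A.~Soffer, \emph{On pointwise decay of linear waves on a Schwarzschild black hole background}, Comm. Math. Phys. \textbf{309} (2012), 51--86.

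\bibitem{Dy}
S.~Dyatlov, \emph{Spectral gaps for normally hyperbolic trapping}, Ann. Inst. Fourier \textbf{66} (2016), 55--82.

\bibitem{DZ}
S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering resonances}, Graduate Studies in Mathematics, vol.~200, Amer. Math. Soc., 2019.

\bibitem{HHV}
D.~H\"afner, P.~Hintz, and A.~Vasy, \emph{Linear stability of slowly rotating Kerr black holes}, Invent. Math. \textbf{223} (2021), 1227--1406.

\bibitem{Hi}
P.~Hintz, \emph{A sharp version of Price's law for wave decay on asymptotically flat spacetimes}, Comm. Math. Phys. \textbf{389} (2022), 491--542.

\bibitem{HV}
P.~Hintz and A.~Vasy, \emph{Global analysis of quasilinear wave equations on asymptotically Kerr--de Sitter spaces}, Int. Math. Res. Not. (2016), no.~17, 5355--5426.

\bibitem{Ko}
W.~Kohn, \emph{Variational methods in nuclear collision problems}, Phys. Rev. \textbf{74} (1948), 1763--1772.

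\bibitem{LM}
P.~Laul and J.~Metcalfe, \emph{Localized energy estimates for wave equations on high-dimensional Schwarzschild space-times}, Proc. Amer. Math. Soc. \textbf{140} (2012), 3247--3262.

\bibitem{LO}
J.~Luk and S.-J. Oh, \emph{Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions}, preprint arXiv:2404.02220 (2024).

\bibitem{MS}
J.~Metcalfe and C.~Sogge, \emph{Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods}, SIAM J. Math. Anal. \textbf{38} (2006), 188--209.

\bibitem{MT}
J.~Metcalfe and D.~Tataru, \emph{Global parametrices and dispersive estimates for variable coefficient wave equations}, Math. Ann. \textbf{353} (2012), 1183--1237.

\bibitem{Me}
N.~Meyers, \emph{An expansion about infinity for solutions of linear elliptic equations}, J. Math. Mech. \textbf{12} (1963), 247--264.

\bibitem{MP}
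R.~Myers and M.~Perry, \emph{Black holes in higher dimensional space-times}, Ann. Physics \textbf{172} (1986), 304--347.

\bibitem{Pe}
P.-B. Peters, \emph{Price's law for scalar waves on $1+4$ dimensional subextremal Myers--Perry spacetimes}, preprint arXiv:2610.33812 (2026).

\bibitem{Pr}
R.~Price, \emph{Nonspherical perturbations of relativistic gravitational collapse. I}, Phys. Rev. D \textbf{5} (1972), 2419--2438.

\bibitem{Sc}
V.~Schlue, \emph{Decay of linear waves on higher-dimensional Schwarzschild black holes}, Anal. PDE \textbf{6} (2013), 515--600.

\bibitem{Ta}
D.~Tataru, \emph{Local decay of waves on asymptotically flat stationary space-times}, Amer. J. Math. \textbf{135} (2013), 361--401.

\bibitem{Va}
A.~Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces (with an appendix by S.~Dyatlov)}, Invent. Math. \textbf{194} (2013), 381--513.

\bibitem{Va2}
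A.~Vasy, \emph{Limiting absorption principle on Riemannian scattering (asymptotically conic) spaces, a Lagrangian approach}, Comm. Partial Differential Equations \textbf{46} (2021), 780--822.

\bibitem{VZ}
A.~Vasy and M.~Zworski, \emph{Semiclassical estimates in asymptotically Euclidean scattering}, Comm. Math. Phys. \textbf{212} (2000), 205--217.

\bibitem{Vo}
G.~Vodev, \emph{Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. \textbf{287} (2014), 825--835.

\bibitem{WZ}
J.~Wunsch and M.~Zworski, \emph{Resolvent estimates for normally hyperbolic trapped sets}, Ann. Henri Poincar\'e \textbf{12} (2011), 1349--1385.

\end{thebibliography}

\end{document}
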